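\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Tt}{\mathcal{T}}
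\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\title{Maximal amenability of radial subalgebras in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the radial operators of an affine building, classical or exotic, generate a maximal amenable subalgebra of the von Neumann algebra of a lattice. This was known in dimension one, for the radial MASA of a free group factor. For a simple Lie group $G$, we prove that the continuous part of $L(G)$ is maximal amenable in the corresponding corner of every ergodic trace-preserving crossed product. It follows that for $n\geq 3$ no proper amenable subalgebra of $L(SL_n(\RR))$ contains $L(SL_n(\ZZ))$.
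\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\Delta$ be a thick, locally finite, regular affine building of irreducible type. By a \emph{lattice} on $\Delta$ we mean a countable group $\Gamma$ acting by type-rotating automorphisms, with finite stabilizers and finite covolume. Let $V$ be the set of vertices whose type lies in the $\Gamma$-orbit of the special type $0$. In types $\widetilde A_1$ and $\widetilde C_n$ we number the diagram so that the thickness parameters at its two ends satisfy $q_0\leq q_n$. The relative position of two vertices of $V$ is a dominant coweight $\lambda$, and summation over the corresponding spheres $V_\lambda(x)$ defines commuting operators on $\ell^2(V)$:
\[
  (A_\lambda f)(x) = \sum_{x'\in V_\lambda(x)} f(x').
\]
They generate the \emph{radial subalgebra} $A$ of the finite von Neumann algebra $M = B(\ell^2(V))^\Gamma$. If $\Gamma$ is simply transitive on $V$, then $M$ is isomorphic to the group von Neumann algebra $L(\Gamma)$. This is the case for a free group acting on its Cayley tree, and for the $\widetilde A_2$ groups of \cite{CMSZ}.

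For free groups this inclusion is well understood. Pytlik \cite{Pytlik} showed that $A$ is a maximal abelian subalgebra (MASA), and R\u adulescu \cite{Radulescu} that it is singular. Cameron, Fang, Ravichandran and White \cite{CFRW} proved that it is maximal amenable, by the method which Popa \cite{Popa} had introduced for the generator MASA. Wen \cite{Wen} then showed that it contains every amenable subalgebra which meets it diffusely.

In dimension at least two, Cartwright and M\l otkowski \cite{CM} proved in 1994 that the radial subalgebra of an $\widetilde A_2$ group is a MASA. As far as we know, even its singularity has remained open. Other subalgebras of these factors are known to be singular \cite{RS} or maximal amenable \cite{JN}, but they come from subgroups. So do those covered by the criterion of Boutonnet and Carderi \cite{BC} and by the recent absorption theorem for hyperbolic groups \cite{ACFI}.

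\bigskip

Our first theorem, proved in Section~\ref{sec_equi}, settles the question of maximal amenability in every dimension. The building need not come from an algebraic group, the lattice need not be uniform, and we allow coefficients.

\begin{introtheorem}\label{thm_A}
  Let $\Gamma$ be a lattice on $\Delta$, with a trace-preserving action on a tracial von Neumann algebra $D$. Assume that the type-preserving subgroup of $\Gamma$ acts ergodically on $D$. Then $A$ is maximal amenable in $M = (D\mathbin{\bar\otimes} B(\ell^2(V)))^\Gamma$. In particular it is a singular MASA.
\end{introtheorem}

For a simply transitive group we have $M\simeq D\rtimes\Gamma$. Some ergodicity is needed, since $D^\Gamma$ commutes with $A$. Taking $D=\CC$ and a tree for $\Delta$, one gets a short proof of the main result of \cite{CFRW}.

Our second theorem, proved in Section~\ref{sec_horo}, concerns Lie groups. It is not limited to the radial operators, and covers all of the regular representation except the discrete series.

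\begin{introtheorem}\label{thm_B}
  Let $G$ be a connected non-compact simple Lie group with finite center, with an ergodic trace-preserving action on a tracial von Neumann algebra $D$. Let $z\in L(G)$ be a projection which vanishes in all discrete series representations. Then $zL(G)z$ is maximal amenable in $z(D\rtimes G)z$.
\end{introtheorem}

Although $G$ is not amenable, $L(G)$ is of type I. It is therefore an amenable algebra containing $L(\Gamma)$, for each lattice $\Gamma\subset G$, and we can now decide when it is a minimal one.

\begin{introcorollary}\label{cor_C}
  Let $G$ be as in Theorem~\ref{thm_B}, with maximal compact subgroup $K$, and let $\Gamma\subset G$ be a lattice.
  \begin{enumerate}
  \item The algebra $B(L^2(G/K))^G$ is a maximal amenable MASA in $B(L^2(G/K))^\Gamma$.
  \item The algebra $L(G)$ is minimal among the amenable von Neumann algebras containing $L(\Gamma)$ if and only if $G$ has no discrete series. This holds for instance if $G=SL_n(\RR)$ with $n\geq 3$, or if $G$ is complex.
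  \end{enumerate}
\end{introcorollary}

\begin{proof}
  The inclusion of commutants $L(G)'\subset L(\Gamma)'$ on $L^2(G)$ is isomorphic to $L(G)\subset L^\infty(\Gamma\backslash G)\rtimes G$. Discrete series have no $K$-fixed vectors, so (1) follows by taking for $z$ the average over $K$. Amenability passes to commutants, so $z=1$ gives one implication in (2). Conversely, a discrete series gives a direct summand $z_0L(G)'$ which is a type I factor. Since $L(\Gamma)'$ has no minimal projection, the relative commutant of this factor in $z_0L(\Gamma)'z_0$ contains a non-trivial projection. Adjoining it to $L(G)'$ gives a larger amenable algebra.
\end{proof}

The closest earlier result is the theorem of Cowling and Steger \cite{CS}, by which irreducible representations of $G$ outside the discrete series remain irreducible on $\Gamma$. It determines the relative commutants of these inclusions on the continuous part, and in particular gives the MASA property in (1).

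\bigskip

The two proofs have the same three steps:
\begin{enumerate}
\item an amenable intermediate algebra $Q$ provides a $Q$-central vector $\xi$, in a Hilbert space on which the boundary of the building or of the symmetric space also acts;
\item centrality forces $\xi$ to be invariant along horospheres, and almost periodic under the transverse flow;
\item expanding horospheres equidistribute, so $y\xi$ is orthogonal to all horospherically invariant vectors when $y$ is orthogonal to the subalgebra.
\end{enumerate}
Since $\xi y$ is still horospherically invariant, the equality $y\xi=\xi y$ forces $y=0$. The division into a localization step and an orthogonality step goes back to \cite{Popa}. The use of central states rather than central sequences comes from Boutonnet and Carderi \cite{BC} and Ozawa \cite{Ozawa}. It gives (1), which we recall in Section~\ref{sec_prelim}.

Step (2) replaces the computations made in \cite{CFRW} with R\u adulescu's basis. On a tree of degree $q+1$, let $S$ be the isometry of $\ell^2(V)$ given by moving one step towards a fixed end. Then
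\[
  S^{*2}-q^{-1/2}S^*A_1+1=0.
\]
On a central vector $A_1$ behaves like a scalar in $[-2\sqrt q,2\sqrt q]$, and the roots of this equation then have modulus one. So $\xi$ lies in the unitary part of the Wold decomposition of $S$. Section~\ref{sec_wold} extends this argument to all buildings, and Section~\ref{sec_equi} obtains (3) from a mixing property of the Hecke operators.

For Lie groups, step (2) amounts to locating the irreducible subrepresentations of a representation induced from the Iwasawa subgroup. Kuhn and Steger \cite{KS} studied the analogous boundary realizations for free groups. We treat this question in Section~\ref{sec_induced}, by an induction over Bruhat cells in the manner of \cite{Bruhat}. Step (3), in Section~\ref{sec_horo}, uses Margulis' thickening argument \cite{Margulis}. We use centrality under the whole subalgebra, and so we do not obtain the analogue of Wen's absorption theorem.

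\section{Preliminaries}\label{sec_prelim}

All von Neumann algebras have separable predual, and amenable means injective. Actions of Lie groups are continuous.

Consider von Neumann algebras $\Nn\subset\Mm\subset B(\Kk)$ and a faithful normal trace $\Tr$ on $\Mm$ which is semifinite on $\Nn$. Let $E:\Mm\to\Nn$ be the trace-preserving conditional expectation. Fix a non-zero projection $p\in\Nn$ of finite trace and an amenable von Neumann algebra $Q$ with $p\Nn p\subset Q\subset p\Mm p$.

By injectivity, $x\mapsto E_Q(pxp)$ extends to a unital completely positive map $\Phi:B(\Kk)\to Q$. The Stinespring space $\Hh=B(\Kk)\otimes_\Phi L^2(Q)$ carries a left action of the $C^*$-algebra $B(\Kk)$, in general not normal, and a commuting normal right action of $Q$. The vector $\xi=1\otimes p$ satisfies
\begin{equation}\label{eq_central}
  \langle x\xi,\xi\rangle=\Tr(pxp)\quad (x\in\Mm),\qquad y\xi=\xi y\quad (y\in Q).
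\end{equation}
The second identity follows by expanding $\|y\xi-\xi y\|^2$.

\begin{lemma}\label{lem_criterion}
  Let $\Hh_0\subset\Hh$ be a closed right $Q$-submodule containing $\Mm\xi$, and let $e$ be a projection on $\Hh_0$ commuting with the right action. Assume that $ex\xi=E(x)\xi$ for all $x$ in a subspace of $\Mm$ which is dense for the seminorm $\|xp\|_2$. Then $Q=p\Nn p$.
\end{lemma}

\begin{proof}
  We have $\|x\xi\|=\|xp\|_2$ and $\|E(x)p\|_2\leq\|xp\|_2$, so the identity holds on all of $\Mm$. In particular $e\xi=\xi$. For $y\in Q$ we get $y\xi=\xi y=e(\xi y)=ey\xi=E(y)\xi$, hence $y=E(y)$.
\end{proof}

\bigskip

For buildings we follow Parkinson \cite{Par1,Par2}, and we use the complete apartment system. Let $\Sigma$ be the Coxeter complex of $\Delta$, with origin of type $0$, fundamental alcove $c_0$ and fundamental sector $\Sigma^+$. The affine Weyl group $\Lambda_0\rtimes W_0$ is generated by reflections $s_0,\ldots,s_n$, and a panel of cotype $i$ lies in $q_i+1\geq 3$ alcoves. Let $\Lambda\supset\Lambda_0$ be the lattice of those coweights $\lambda$ whose translation $t_\lambda$ permutes the types as some element of $\Gamma$ does. Put $\Lambda^+=\Lambda\cap\Sigma^+$ and $\widetilde W=\Lambda\rtimes W_0$.

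A \emph{chart} is a type-preserving embedding $\Sigma\to\Delta$, precomposed with an element of $\widetilde W$. For $\lambda\in\Lambda^+$ we have $x'\in V_\lambda(x)$ if some chart sends $(0,\lambda)$ to $(x,x')$. The sets $V_\lambda(x)$ partition $V$, and the operators $A_\lambda$ span a commutative $*$-algebra $\Aa$.

Let $\Cc$ be the set of restrictions of charts to $c_0$. An element $c\in\Cc$ is an alcove with a base vertex $c(0)\in V$. We write $\delta(c,c')=w\in\widetilde W$ if $c=\psi|_{c_0}$ and $c'=\psi\circ w|_{c_0}$ for some chart $\psi$. For functions $g$ on $\Cc$ and $f$ on $V$, put
\[
  (T_wg)(c)=\sum_{\delta(c,c')=w}g(c'),\qquad (\iota f)(c)=f(c(0)).
\]
The operators $T_w$ represent the extended affine Hecke algebra. In particular $T_wT_{w'}=T_{ww'}$ when the lengths add, and $\iota^*T_w\iota\in\Aa$. The length of $t_\lambda$ is additive on $\Lambda^+$. So the number $q_\lambda$ of terms in the sum defining $T_{t_{-\lambda}}$ is multiplicative in $\lambda\in\Lambda^+$.

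Fix a chamber at infinity. For $x\in V$, choose a chart $\psi$ which maps $\Sigma^+$ onto the sector from $x$ to this chamber, and write
\[
  c_x=\psi|_{c_0},\qquad x+\lambda=\psi(\lambda)\quad(\lambda\in\Lambda^+).
\]
We also fix $\mu\in\Lambda_0$ in the interior of $\Sigma^+$. We shall use three known results.

\begin{itemize}
\item[(B1)] The formula $\theta_\lambda=q_\lambda^{-1/2}T_{t_{-\lambda}}$, for $\lambda\in\Lambda^+$, extends to a representation $\theta$ of $\CC[\Lambda]$. There is an algebra isomorphism $a:\CC[\Lambda]^{W_0}\to\Aa$ with $\theta(b)\iota=\iota\,a(b)$. This is the Satake isomorphism in Bernstein's form, see \cite{Lusztig} and \cite[Section~6]{Par1}.
\item[(B2)] Under this isomorphism, every character of the norm closure of $\Aa$ is given by evaluation at a \emph{unitary} character of $\Lambda$, see \cite[Chapter~V]{Macdonald} and \cite{Par2}. This is where the convention $q_0\leq q_n$ enters.
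\item[(B3)] For each $R$ there are a finite set $\Pi\subset\Lambda$ and an integer $l$, with $l\mu-\Pi\subset\Lambda^+$, such that the following holds \cite[Section~3]{Par2}. If $x,x'\in V$ are at distance at most $R$, there is $h=h(x,x')\in\Pi$ with $x+\lambda=x'+(\lambda-h)$ for all $\lambda\in l\mu+\Lambda^+$.
\end{itemize}
The references work with the full coweight lattice, and the statements for $\Lambda$ follow by restriction.

\bigskip

Let now $G$ be as in Theorem~\ref{thm_B}. We use a Cartan decomposition $\fg=\mathfrak k\oplus\fp$ and an Iwasawa decomposition $G=KB$, with $B=\exp(\fa)N$. Define $H(g)\in\fa$ by $g\in K\exp(H(g))N$. Let $\rho$ be the half sum of the positive roots, counted with multiplicity. Let $\bar N$ be the group opposite to $N$, and $P_0=Z_K(\fa)B$ the minimal parabolic subgroup.

If $\sigma$ is a unitary representation of $B$ on a separable Hilbert space $\Ff$, then $\Ind\sigma$ consists of the functions $v:G\to\Ff$ such that
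\[
  v(gb)=e^{-\rho(H(b))}\sigma(b)^{-1}v(g),\qquad \|v\|^2=\int_K\|v(k)\|^2\,dk<\infty.
\]
The group $G$ acts by left translations $u_g$. An operator commuting with $\sigma$ acts pointwise on $\Ind\sigma$, and we keep the same letter for it. By Sobolev's lemma, the $K$-smooth vectors are smooth functions, and convergence together with all $K$-derivatives implies pointwise convergence.

For $X\in\fp\setminus\{0\}$, let $U_X$ be the unipotent subgroup whose Lie algebra is the sum of the negative eigenspaces of $\ad X$. Let $P_X=Z_G(X)U_{-X}$ be the opposite parabolic subgroup, and $\rho_X$ the half sum of the positive eigenvalues of $\ad X$. We call an irreducible representation \emph{properly induced} if it is contained in some $\Ind_{P_X}^G\nu$, where $\nu$ is unitary, trivial on $U_{-X}$ and scalar on $\exp(\RR X)$. By Harish-Chandra's Plancherel theorem \cite{HC}, almost every irreducible representation outside the discrete series is properly induced.

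We also use Moore's theorem \cite{Moore}: in a unitary representation of $G$, a vector fixed by a closed non-compact subgroup is fixed by $G$. It will be combined with the following mean ergodic theorem.

\begin{lemma}\label{lem_mean}
  Let $U$ be a unimodular group, with automorphisms $\beta_t$ such that $\beta_t^{-1}(u)\to 1$ as $t\to\infty$, for all $u\in U$. Let $\sigma$ be a unitary representation of $U$ and $e_U$ the projection onto its fixed vectors. Then for $\psi\in L^1(U)$ the operators $\int\psi(u)\sigma(\beta_t(u))\,du$ converge strongly to $(\int\psi)\,e_U$.
\end{lemma}

\begin{proof}
  This is clear on fixed vectors. Their orthogonal complement is spanned by the vectors $\sigma(u')\eta-\eta$. The image of such a vector has norm at most $\|\psi(\,\cdot\,\beta_t^{-1}(u')^{-1})-\psi\|_1\|\eta\|$, which tends to $0$.
\end{proof}

\section{The Wold Decomposition of a Central Vector}\label{sec_wold}

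In this section and the next we work under the hypotheses of Theorem~\ref{thm_A}. The algebra $M$ acts on $\Kk=\ell^2(V,L^2(D))$. Its elements are $\Gamma$-equivariant kernels $y(x,x')\in D$, and its trace is
\[
  \tau(y)=\kappa\sum_{x\in\Gamma\backslash V}|\Gamma_x|^{-1}\tau(y(x,x)),
\]
where $\kappa$ is chosen so that $\tau(1)=1$. We fix an amenable algebra $Q$ with $A\subset Q\subset M$, and take $\Hh$ and $\xi$ as in \eqref{eq_central}, with $\Nn=A$ and $p=1$. We will show that $\xi$ is a sum of eigenvectors of a shift, with eigenvalues in $A$.

\begin{lemma}\label{lem_preimages}
  For $\lambda\in\Lambda^+$, $x\in V$ and any function $g$ on $\Cc$ we have
  \[
    \sum_{x'+\lambda=x}g(c_{x'})=(T_{t_{-\lambda}}g)(c_x).
  \]
\end{lemma}

\begin{proof}
  The map $x'\mapsto c_{x'}$ is injective, and $x'+\lambda=x$ implies $\delta(c_{x'},c_x)=t_\lambda$. Conversely, assume $\delta(c,c_x)=t_\lambda$. Since lengths add, $\delta(c,c_{x+\nu})=t_{\lambda+\nu}$ for all $\nu\in\Lambda^+$. A map from a set of alcoves of $\Sigma$ to $\Delta$ which preserves Weyl distances extends to $\Sigma$ \cite[Theorem~5.73]{AB}. So there is a chart sending $c_0$ to $c$ and each $t_{\lambda+\nu}c_0$ to $c_{x+\nu}$. By convexity it sends $\lambda+\Sigma^+$ onto our sector at $x$. Hence $c=c_{x'}$ and $x'+\lambda=x$, where $x'=c(0)$.
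\end{proof}

\begin{notation}
  For $\lambda\in\Lambda^+$ and $f\in\Kk$ put $(S_\lambda f)(x)=q_\lambda^{-1/2}f(x+\lambda)$. We write $S=S_\mu$.
\end{notation}

By Lemma~\ref{lem_preimages} the map $x\mapsto x+\lambda$ is $q_\lambda$-to-one. Thus the $S_\lambda$ are commuting isometries, and
\begin{equation}\label{eq_adjoint}
  (S_\lambda^*f)(x)=(\theta_\lambda\iota f)(c_x).
\end{equation}
The next relation is a building version of the classical factorization of Hecke polynomials, for which see \cite{Andrianov}.

\begin{lemma}\label{lem_polynomial}
  There are unitaries $u_1,\ldots,u_r\in A$ such that the coefficients $a_j\in A$ of the polynomial $\prod_i(X-u_i)=\sum_jX^ja_j$ satisfy $\sum_jS^{*j}a_j=0$.
\end{lemma}

\begin{proof}
  Denote by $[\lambda]$ the basis elements of $\CC[\Lambda]$, and expand $\prod_{w\in W_0}(X-[w\mu])=\sum_jX^jb_j$. The $b_j$ are $W_0$-invariant, and we put $a_j=a(b_j)$. The polynomial vanishes at $X=[\mu]$, so (B1) gives $\sum_j\theta_{j\mu}\iota a_j=0$. By \eqref{eq_adjoint} we obtain $\sum_jS^{*j}a_j=0$.

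  By (B2), at every character of the norm closure of $\Aa$ the roots of $\sum_jX^ja_j$ have modulus one. A Borel enumeration of these roots gives the unitaries $u_i$, by functional calculus.
\end{proof}

Since the left action on $\Hh$ need not be normal, we must keep track of a continuity property.

\begin{notation}
  A vector $\eta\in\Hh$ is \emph{tame} if $\langle d_n\eta,\eta\rangle\to 0$ for every bounded sequence of positive diagonal elements $d_n\in M$ with $\tau(d_n)\to 0$.
\end{notation}

\begin{lemma}\label{lem_tame}
  The tame vectors form a closed subspace which contains $\xi$, and which is stable under the operators $S_\lambda$ and under the right action of $Q$.
\end{lemma}

\begin{proof}
  Only the stability under $S_\lambda$ needs an argument. If $d\in M$ is positive and diagonal, then $S_\lambda^*dS_\lambda$ is multiplication by $q_\lambda^{-1}\sum_{x'+\lambda=x}d(x',x')$. It is dominated by the diagonal part $d'\in M$ of $A_\lambda^*dA_\lambda$. Finally $\|d'\|\leq\|A_\lambda\|^2\|d\|$ and $\tau(d')\leq\|A_\lambda\|^2\tau(d)$.
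\end{proof}

\begin{proposition}\label{prop_wold}
  The vector $\xi$ is a finite sum of tame vectors $\eta$, each of which satisfies $\eta=S\eta u$ for some unitary $u\in A$.
\end{proposition}

\begin{proof}
  Consider the commuting isometries $Y_i:\eta\mapsto S\eta u_i$ of $\Hh$. By centrality and Lemma~\ref{lem_polynomial} we have $\sum_jS^{*j}\xi a_j=0$. Multiplying on the right by $u_1^*\cdots u_r^*$, we get
  \[
    \prod_i(Y_i^*-1)\,\xi=0.
  \]
  Let $p_i$ be the projection onto $\ker(Y_i-1)=\ker(Y_i^*-1)$. It is the strong limit of the Ces\`aro means of the powers of $Y_i$. Hence the $p_i$ commute with one another and with all $Y_j$ and $Y_j^*$, and they preserve tameness by Lemma~\ref{lem_tame}.

  Each $Y_i^*-1$ is injective on the range of $\prod_j(1-p_j)$, so that $\prod_j(1-p_j)\xi=0$. Expanding this product, we write $\xi$ as a sum of vectors $\pm p_{i_1}\cdots p_{i_k}\xi$ with $k\geq1$. Such a vector is tame and fixed by $Y_{i_1}$.
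\end{proof}

\section{Equidistribution in the Building}\label{sec_equi}

We now show that the compressions $S^{*n}yS^n$ of an element $y$ orthogonal to $A$ become small. They are described by the powers of the averaging operator $\Tt=q_\mu^{-1}T_{t_{-\mu}}$, which we study first.

\begin{notation}
  Let $\Ee$ be the Hilbert space of $\Gamma$-equivariant functions $g:\Cc\to L^2(D)$, with norm
  \[
    \|g\|_\Ee^2=\kappa\sum_{c\in\Gamma\backslash\Cc}|\Gamma_c|^{-1}\|g(c)\|_2^2
    =\kappa\sum_{x\in\Gamma\backslash V}|\Gamma_x|^{-1}\sum_{c(0)=x}\|g(c)\|_2^2 .
  \]
\end{notation}

\begin{lemma}\label{lem_mixing}
  If $g\in\Ee$ is orthogonal to the constant function $1$, then $\|\Tt^ng\|_\Ee\to0$.
\end{lemma}

\begin{proof}
  We follow Halperin's argument for products of projections \cite{Halperin}. The operator $e_i=(1+T_{s_i})/(1+q_i)$ averages over the finite classes of a $\Gamma$-invariant equivalence relation on $\Cc$. It is therefore an orthogonal projection of $\Ee$. The operator $\Tt_i=q_i^{-1}T_{s_i}$ equals $e_i-q_i^{-1}(1-e_i)$, and since $q_i\geq2$ it satisfies
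  \[
    \|f-\Tt_if\|^2\leq 3\,(\|f\|^2-\|\Tt_if\|^2)\qquad(f\in\Ee).
  \]
  A reduced expression of $t_{-\mu}$ gives $\Tt=\Tt_{i_1}\cdots\Tt_{i_m}$. Every index occurs in it, because a proper subset of the simple reflections generates a finite group. By telescoping and Cauchy--Schwarz,
  \[
    \|f-\Tt f\|^2\leq 3m\,(\|f\|^2-\|\Tt f\|^2).
  \]
  Applying this to $\Tt^nf$, we find $\Tt^n(1-\Tt)f\to0$. As $\Tt$ is a contraction, it follows that $\Tt^n\to0$ strongly on $\ker(1-\Tt)^\perp$.

  If $\Tt f=f$, the first inequality shows that $f$ is fixed by every $\Tt_i$. Any two alcoves are joined by a gallery, so $f(c)$ only depends on the type of $c(0)$. The values of $f$ are then fixed by the type-preserving subgroup of $\Gamma$, hence are scalars. They are all equal, since $\Gamma$ is transitive on the types occurring in $V$. Thus $\ker(1-\Tt)=\CC1$.
\end{proof}

For a bounded function $g:\Cc\to D$, let $m(g)\in B(\Kk)$ be multiplication by $x\mapsto g(c_x)$. We say that $y\in M$ has \emph{finite propagation} if there is $R$ such that $y(x,x')=0$ when $x$ and $x'$ are at distance more than $R$.

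\begin{lemma}\label{lem_compression}
  Let $y\in M$ have finite propagation and satisfy $E(y)=0$. There are integers $k,l\geq0$, and finitely many coweights $\lambda_h\in\Lambda^+$ and bounded equivariant functions $g_h:\Cc\to D$ orthogonal to $1$ in $\Ee$, such that
  \[
    S^{*(l+n)}\,y\,S^{k+l+n}=\sum_h m(\Tt^ng_h)\,S_{\lambda_h}\qquad(n\geq0).
  \]
\end{lemma}

\begin{proof}
  Take $\Pi$ and $l$ from (B3), and put $y_h=yA_{l\mu-h}$ for $h\in\Pi$. When $y(x,x')\neq0$, the vertex $x+l\mu$ belongs to $V_{l\mu-h}(x')$ exactly for $h=h(x,x')$. Hence
  \[
    F_h(x):=y_h(x,x+l\mu)=\sum_{x':\,h(x,x')=h}y(x,x').
  \]
  Choose $k$ with $k\mu+\Pi\subset l\mu+\Lambda^+$, and put $\lambda_h=k\mu+h$. By (B3) we have $x'+k\mu=x+\lambda_h$ when $h(x,x')=h$. Viewing $F_h$ as a multiplication operator, we see that $yS^k$ is a linear combination of the operators $F_hS_{\lambda_h}$.

  The operator $S^{*j}F_hS^j$ is multiplication by $q_\mu^{-j}\sum_{x'+j\mu=x}F_h(x')$. Lemma~\ref{lem_preimages} thus gives $S^{*l}F_hS^l=m(g_h)$, where
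  \[
    g_h(c)=q_\mu^{-l}\sum_{\delta(c,c')=t_{-l\mu}}y_h(c'(0),c(0)).
  \]
  This function is bounded and equivariant. The same lemma gives $S^{*n}m(g_h)S^n=m(\Tt^ng_h)$. Since $S$ commutes with $S_{\lambda_h}$, we obtain the stated formula after multiplying each $g_h$ by a constant.

  It remains to compute the mean of $g_h$. Put $a'=q_\mu^{-l}\iota^*T_{t_{-l\mu}}\iota\in\Aa$. Then $\sum_{c(0)=x}g_h(c)=(a'y_h)(x,x)$, and therefore $\langle g_h,1\rangle=\tau(a'yA_{l\mu-h})=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm_A}]
  Let $e$ be the projection onto $\bigcap_nS^n\Hh$. It commutes with the right action of $Q$, and $\|e\zeta\|=\lim_n\|S^{*n}\zeta\|$ for all $\zeta\in\Hh$. Let $\eta$ be one of the summands of $\xi$ given by Proposition~\ref{prop_wold}. We have $\eta=S^n\eta u^n$ for all $n$. In particular $e\xi=\xi$.

  Let $y\in M$ have finite propagation and satisfy $E(y)=0$. By Lemma~\ref{lem_compression},
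  \[
    \|S^{*(l+n)}y\eta\|=\|S^{*(l+n)}yS^{k+l+n}\eta\|\leq\sum_h\|m(\Tt^ng_h)S_{\lambda_h}\eta\|.
  \]
  The operator $|m(\Tt^ng_h)|^2$ is dominated by the diagonal element $d_n\in M$ with entries $\sum_{c(0)=x}|\Tt^ng_h(c)|^2$. This sequence is bounded, because $\Tt$ is an averaging operator. Moreover $\tau(d_n)=\|\Tt^ng_h\|_\Ee^2\to0$ by Lemma~\ref{lem_mixing}. The vectors $S_{\lambda_h}\eta$ are tame, so we conclude that $ey\eta=0$, and hence $ey\xi=0$.

  If $y$ is any element of finite propagation, then $E(y)\in\Aa$, since the $A_\lambda$ form an orthogonal basis of $L^2(A)$. Applying the above to $y-E(y)$, we get
  \[
    ey\xi=eE(y)\xi=e(\xi E(y))=E(y)\xi.
  \]
  Truncation of kernels shows that these elements are $\|\cdot\|_2$-dense in $M$. So $Q=A$ by Lemma~\ref{lem_criterion}. Finally, a unitary normalizing $A$ generates together with $A$ an amenable algebra, so it lies in $A$. Thus $A$ is a singular MASA.
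\end{proof}

\section{Subrepresentations of Induced Representations}\label{sec_induced}

We turn to Lie groups. The counterpart of Proposition~\ref{prop_wold} is a statement about unitary representations alone, Proposition~\ref{prop_values} below. Throughout the section, $\sigma$ is a unitary representation of $B$ on $\Ff$. An \emph{eigenvector for} $X\in\fa$ is a non-zero common eigenvector of the operators $\sigma(\exp tX)$, $t\in\RR$.

\begin{lemma}\label{lem_bruhat}
  Assume that no non-zero element of $\fa$ has an eigenvector in $\Ff$. Then $\Ind\sigma$ contains no properly induced representation.
\end{lemma}

\begin{proof}
  Let $\Theta:\Ind_{P_X}^G\nu\to\Ind\sigma$ be a bounded intertwiner. Put $a_t=\exp tX$ and $U=U_X$, and write $\nu(a_t)=e^{i\lambda t}$. We show that $\Theta=0$.

  \medskip\noindent{\bf Step 1: a limit formula.}
  Take $\psi\in C_c^\infty(U)$ with $\int\psi=1$, and a smooth vector $\zeta$ of $\nu$. Let $\psi\otimes\zeta$ be the section supported in the open cell $UP_X$ whose restriction to $U$ is $\psi\zeta$. These sections are smooth and span a dense subspace. We have
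  \[
    e^{(\rho_X-i\lambda)t}\,u_{a_t}(\psi\otimes\zeta)=\psi_t\otimes\zeta,\qquad \psi_t(u)=e^{2\rho_Xt}\psi(a_{-t}ua_t).
  \]
  As $t\to\infty$, $(\psi_t)$ is an approximate identity. So $(\psi*\psi_t)\otimes\zeta$ converges to $\psi\otimes\zeta$ together with all its $K$-derivatives. Hence $v=\Theta(\psi\otimes\zeta)$ is a smooth function, and
  \begin{equation}\label{eq_limit}
    v(g)=\lim_{t\to\infty}e^{(\rho_X-i\lambda)t}\int_U\psi(u)\,v(a_{-t}u^{-1}g)\,du\qquad(g\in G).
  \end{equation}

  We claim that $v(g)=0$ whenever $v\in\Ind\sigma$ is smooth and satisfies \eqref{eq_limit} for some $X$, $\lambda$ and $\psi$. The proof is by induction on the dimension of the orbit $O$ of $gP_0\in G/P_0$ under $U$.

  By the Bruhat decomposition of $G$ and the Iwasawa decomposition of $Z_G(X)$, we can write $g\in UkB$ with $k\in K$ and $\Ad(k^{-1})X\in\fa$. The translate $u_{k^{-1}}v$ satisfies \eqref{eq_limit} for $\Ad(k^{-1})X$. So we may assume that $X\in\fa$ and $g\in U$. Put $U^-=U\cap\bar N$ and $U^+=U\cap N$. Multiplication $U^-\times U^+\to U$ is a diffeomorphism which preserves suitably normalized Haar measures, and $\bar n\mapsto\bar nP_0$ identifies $U^-$ with $O$.

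  \medskip\noindent{\bf Step 2: $v$ is integrable on $U^-$.}
  We may assume that $U^-$ is not trivial. Realize $G/P_0$ as a real algebraic submanifold of a Euclidean space. The orbit $O$ is semialgebraic, and closed in the open cell $\bar NP_0/P_0$. Its frontier $\partial O$ is compact, $U$-invariant and of smaller dimension. By the induction hypothesis, $v$ vanishes above $\partial O$. Since $v$ is Lipschitz on $K$,
  \[
    \|v(\bar n)\|\leq C\,e^{-\rho(H(\bar n))}\dist(\bar nP_0,\partial O).
  \]
  The distance is a semialgebraic function of $\log\bar n$ which tends to $0$ at infinity. It is therefore bounded by a multiple of a negative power of $1+|\log\bar n|$. On the other hand $e^{\rho(H(\bar n))}$ grows at most polynomially. Hence for some $\varepsilon>0$,
  \[
    \|v(\bar n)\|\leq C'e^{-(1+\varepsilon)\rho(H(\bar n))}.
  \]
  The group $U^-$ has the form $\bar N\cap wNw^{-1}$, with $w$ in the Weyl group: use the chamber containing $-X+X'$, for a small regular dominant $X'\in\fa$. The right-hand side is integrable over such a group by the Gindikin--Karpelevich formula \cite[Chapter~IV, \S6]{Helgason}. We put $I=\int_{U^-}v(\bar n)\,d\bar n$.

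  \medskip\noindent{\bf Step 3: computation of the limit.}
  Put $\psi'(u)=\psi(gu^{-1})$. The integral in \eqref{eq_limit} equals $\int_U\psi'(u)v(a_{-t}u)\,du$. We substitute $u=(a_t\bar na_{-t})\,n$, with $\bar n\in U^-$ and $n\in U^+$. The roots of $U^-$ are the $-\alpha$ with $\alpha>0$ and $\alpha(X)>0$, so the Jacobian is $e^{-(\rho_X+\rho(X))t}$. Moreover
  \[
    v(a_{-t}u)=v(\bar n\,a_{-t}n)=e^{\rho(X)t}\sigma(n^{-1}a_t)\,v(\bar n).
  \]
  The real exponentials cancel, and we obtain
  \[
    v(g)=\lim_{t\to\infty}e^{-i\lambda t}\int_{U^-}\int_{U^+}\psi'(a_t\bar na_{-t}\,n)\,\sigma(n^{-1}a_t)\,v(\bar n)\,dn\,d\bar n .
  \]
  The functions $n\mapsto\psi'(a_t\bar na_{-t}n)$ are uniformly bounded in $L^1(U^+)$, and for each $\bar n$ they converge there to $\psi'|_{U^+}$. By Step 2 and dominated convergence,
  \[
    v(g)=\lim_{t\to\infty}e^{-i\lambda t}\sigma(a_t)\int_{U^+}\psi'(n)\,\sigma(a_{-t}n^{-1}a_t)\,I\,dn .
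  \]
  By Lemma~\ref{lem_mean} the last integral has a limit $I'$ in norm. Thus $v(g)=\lim e^{-i\lambda t}\sigma(a_t)I'$, which implies $\sigma(a_s)v(g)=e^{i\lambda s}v(g)$ for all $s$. By our assumption $v(g)=0$. This proves the claim, and $\Theta$ vanishes on a dense subspace.
\end{proof}

\begin{notation}
  Let $X_1,\ldots,X_r\in\fa$ be the basis dual to the simple roots $\alpha_1,\ldots,\alpha_r$. Let $N_j=U_{-X_j}$, a normal subgroup of $B$ contained in $N$, with Lie algebra $\fn_j$. A vector of $\Ff$ is \emph{horospherical} if, for some $j$, it is fixed by $N_j$ and is an eigenvector for $X_j$.
\end{notation}

\begin{proposition}\label{prop_values}
  Let $\pi\subset\Ind\sigma$ be a properly induced irreducible subrepresentation. Then the elements of $\pi$ take their values in the closed span of the horospherical vectors.
\end{proposition}

\begin{proof}
  Let $e_j$ be the projection onto $\Ff^{N_j}$, and $f_j\leq e_j$ the projection onto the closed span of the eigenvectors for $X_j$ in $\Ff^{N_j}$. The group $\exp(\RR X_j)$ is central in $B/N_j$. So both ranges are invariant under $\sigma(B)$ and under its commutant. The projections $e_j$ and $f_j$ therefore lie in the center of $\sigma(B)''$.

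  Let $\eta$ be an eigenvector for some $X\neq0$ in $\fa$, and put $a_t=\exp tX$. Then $\|\sigma(n)\eta-\eta\|=\|\sigma(a_tna_{-t})\eta-\eta\|$ for all $n\in N$ and $t\in\RR$. Hence $\eta$ is fixed by $\exp\fg_\alpha$ for each positive root with $\alpha(X)\neq0$. The subalgebra generated by these root spaces is an ideal of $\fn$, and it contains some $\fg_{\alpha_j}$. Since $\fn$ is generated by the simple root spaces, this ideal contains $\fn_j$, so that $e_j\eta=\eta$. Lemma~\ref{lem_bruhat} thus applies to the range of $\prod_j(1-e_j)$, and gives $\prod_j(1-e_j)v=0$ for all $v\in\pi$.

  It now suffices to prove that $e_jv=f_jv$ for smooth $v\in\pi$. The function $w=e_jv$ is smooth and right $N_j$-invariant. It is an eigenfunction of the center $\mathcal Z(\fg)$ of the enveloping algebra $\mathcal U(\fg)$, which we let act by right derivatives. Let $\fl$ be the centralizer of $X_j$ in $\fg$. The unnormalized Harish-Chandra homomorphism $\gamma:\mathcal Z(\fg)\to\mathcal Z(\fl)$ satisfies $\Omega-\gamma(\Omega)\in\mathcal U(\fg)\fn_j$, and $\mathcal Z(\fl)$ is a finitely generated module over its image. So the image of $\gamma$ acts on $w$ by scalars, and $X_j\in\mathcal Z(\fl)$ is integral over this image. Consequently a non-zero polynomial in $X_j$ annihilates $w$. For each $g$, the function
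  \[
    t\mapsto w(g\exp tX_j)=e^{-\rho(X_j)t}\sigma(\exp(-tX_j))\,w(g)
  \]
  then solves a linear differential equation with constant coefficients. Its values span a finite-dimensional space, so $w(g)$ is a finite sum of eigenvectors for $X_j$ in $\Ff^{N_j}$.
\end{proof}

\section{Expanding Horospheres}\label{sec_horo}

It remains to prove the orthogonality statement for Lie groups, and to deduce Theorem~\ref{thm_B} by disintegration. Denote by $\alpha$ the ergodic action of $G$ on $(D,\tau)$. Choose a separable, unital, weakly dense and $G$-invariant $C^*$-subalgebra $D_0\subset D$ on which the action is norm continuous.

Let $(m,\sigma)$ be a covariant representation of $(D_0,B)$ on $\Ff$. Then $D_0$ acts on $\Ind\sigma$ by
\[
  (dv)(g)=m(\alpha_{g^{-1}}(d))\,v(g).
\]
The group $Z=\bigcap_jN_j$ is closed and normal in $B$. It is not compact: the restricted root system of $G$ is irreducible, so $Z$ contains the root group of the highest root. Let $e$ be the projection onto $\Ff^Z$. It lies in the center of $\sigma(B)''$.

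\begin{notation}
  A bounded sequence $(d_n)$ in $D_0$ is \emph{negligible} if $\|d_n\|_2\to0$ and if $\sup_n\|\alpha_g(d_n)-d_n\|\to0$ as $g\to1$. A vector $\eta\in\Ff$ is \emph{tame} if $m(d_n)\eta\to0$ for every negligible sequence.
\end{notation}

Translates of negligible sequences are negligible. Hence the tame vectors form a closed $\sigma(B)$-invariant subspace.

\begin{lemma}\label{lem_horo}
  If $\eta\in\Ff$ is tame and horospherical, then $e\,m(d)\eta=\tau(d)\eta$ for all $d\in D_0$.
\end{lemma}

\begin{proof}
  Choose $j$ such that $\eta$ is fixed by $N_j$ and is an eigenvector for $X_j$, and put $a_t=\exp tX_j$. Take $d\in D_0$ with $\tau(d)=0$ and a probability density $\psi\in C_c^\infty(N_j)$. For $t\geq0$ put
  \[
    d_t=\int_{N_j}\psi(n)\,\alpha_{na_{-t}}(d)\,dn .
  \]
  The invariance properties of $\eta$ give $\langle m(d_t)\eta,\eta\rangle=\langle m(d)\eta,\eta\rangle$.

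  Let us check that $(d_t)$ is negligible as $t\to\infty$ through the integers. We have $\alpha_{a_t}(d_t)=\int\psi(n)\alpha_{a_tna_{-t}}(d)\,dn$. So $\|d_t\|_2\to0$, by Lemma~\ref{lem_mean} and Moore's theorem.

  For $g$ near $1$ and $n$ in a compact neighborhood of the support of $\psi$, write $gn=\varphi_g(n)p_g(n)$ in the open set $N_jP_{-X_j}$. As $g\to1$, the map $\varphi_g$ tends to the identity in the $C^1$ topology and $p_g$ tends uniformly to $1$. We have
  \[
    \alpha_g(d_t)=\int_{N_j}\psi(n)\,\alpha_{\varphi_g(n)a_{-t}}\big(\alpha_{a_tp_g(n)a_{-t}}(d)\big)\,dn .
  \]
  For $t\geq0$, $\Ad(a_t)$ has norm at most $1$ on the Lie algebra of $P_{-X_j}$. Hence the inner term tends to $d$ in norm as $g\to1$, uniformly in $n$ and $t$. The image of the measure $\psi\,dn$ under $\varphi_g$ tends to $\psi\,dn$ in total variation. It follows that $\sup_{t\geq0}\|\alpha_g(d_t)-d_t\|\to0$, as required.

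  Since $\eta$ is tame, we conclude that $\langle m(d)\eta,\eta\rangle=0$. Thus $\langle m(d)\eta,\eta\rangle=\tau(d)\|\eta\|^2$ for all $d\in D_0$. The map $d\mapsto m(d)\eta$ then extends to a bounded $Z$-equivariant map $L^2(D)\to\Ff$. This map intertwines the projections onto the $Z$-fixed vectors, and $L^2(D)^Z=\CC1$ by Moore's theorem.
\end{proof}

\begin{proposition}\label{prop_orth}
  Let $\xi\in\Ind\sigma$ generate under $G$ a multiple of a properly induced irreducible representation. Assume that $\langle d\xi,\xi\rangle=\tau(d)\|\xi\|^2$ for all $d\in D_0$. Then $e\,d\,\xi=\tau(d)\xi$ for all $d\in D_0$.
\end{proposition}

\begin{proof}
  We first show that the values of $\xi$ are tame. For $f\in C_c^\infty(G)$, the vector $v=\int f(g)u_g\xi\,dg$ is a smooth function, and $\|dv\|\leq\|f\|_1\|d\|_2\|\xi\|$. If $(d_n)$ is negligible, the functions $k\mapsto\|m(\alpha_{k^{-1}}(d_n))v(k)\|$ therefore tend to $0$ in $L^2(K)$. They are equicontinuous, so they tend to $0$ at $k=1$. Hence $v(1)$ is tame. Translating $f$, we see that every value of $v$ is tame. As $\xi$ is a limit of such vectors $v$, almost all its values are tame.

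  By Proposition~\ref{prop_values}, these values also lie in the closed span of the horospherical vectors. The projection onto the tame vectors commutes with $\sigma$, so they lie in the closed span of the tame horospherical vectors. Lemma~\ref{lem_horo} then gives $e\,m(\alpha_{g^{-1}}(d))\xi(g)=\tau(d)\xi(g)$ almost everywhere.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm_B}]
  Represent $\Mm=D\rtimes G$ on $\Kk=L^2(G,L^2(D))$ by
  \[
    (u_g\zeta)(h)=\zeta(g^{-1}h),\qquad (d\zeta)(h)=\alpha_{h^{-1}}(d)\zeta(h).
  \]
  Put $\Nn=L(G)=\int^\oplus B(H_\pi)\,d\pi$, where $d\pi$ is the Plancherel measure. The formula $E(du_g)=\tau(d)u_g$ defines a normal conditional expectation onto $\Nn$. Its composition with $x\mapsto\int\tr(x_\pi)\,d\pi$ is a trace $\Tr$ on $\Mm$.

  The projection $z$ is an increasing limit of projections of finite trace in $\Nn$, and corners of amenable algebras are amenable. So it suffices to prove that $Q=p\Nn p$ when $p\leq z$ is such a projection and $Q$ is amenable with $p\Nn p\subset Q\subset p\Mm p$. Take $\Hh$ and $\xi$ as in \eqref{eq_central}.

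  The algebra $C(G/B)$ acts on $\Kk$ by multiplication, hence on $\Hh$. Let $\Hh_0$ be the closed span of the vectors $\varphi\,d\,u_g\,\xi\,y$, with $\varphi\in C(G/B)$, $d\in D_0$, $g\in G$ and $y\in Q$. Since $\|x\xi\|=\|xp\|_2$ for $x\in\Mm$, this space is separable, it contains $\Mm\xi$, and $G$ acts on it continuously. It carries a covariant representation of $C(G/B)\otimes D_0$ and $G$.

  By the imprimitivity theorem \cite{Takesaki,Green}, we have $\Hh_0=\Ind\sigma$ for a covariant representation $(m,\sigma)$ of $(D_0,B)$ on a space $\Ff$. Moreover, the operators commuting with $C(G/B)$, $D_0$ and $G$ are given pointwise by operators commuting with $m$ and $\sigma$. This applies to the right action of $Q$, which therefore commutes with $e\in\sigma(B)''$.

  The center $L^\infty(\widehat G)$ of $\Nn$ acts on the right through $x\mapsto xp\in Q$. Disintegrate $(m,\sigma)$ with respect to this action. Then $\Hh_0=\int^\oplus\Ind\sigma_\pi\,d\pi$ and $\xi=\int^\oplus\xi_\pi\,d\pi$, and $e$ is the direct integral of the projections $e_\pi$ onto the $Z$-fixed vectors. For $x\in L^\infty(\widehat G)$, \eqref{eq_central} gives
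  \[
    \int x(\pi)\langle du_g\xi_\pi,\xi_\pi\rangle\,d\pi=\Tr(p\,du_g\,xp)=\tau(d)\int x(\pi)\tr(\pi(g)p_\pi)\,d\pi .
  \]
  By separability, for almost every $\pi$ we have
  \[
    \langle du_g\xi_\pi,\xi_\pi\rangle=\tau(d)\tr(\pi(g)p_\pi)\qquad(d\in D_0,\ g\in G).
  \]
  Thus $\xi_\pi$ generates a multiple of $\pi$, and $\langle d\xi_\pi,\xi_\pi\rangle=\tau(d)\|\xi_\pi\|^2$. If $\pi$ is in the discrete series, then $p_\pi=0$ and $\xi_\pi=0$. Almost every other $\pi$ is properly induced, and Proposition~\ref{prop_orth} gives $e_\pi d\,\xi_\pi=\tau(d)\xi_\pi$.

  Integrating, we obtain $e\,u_gd\,\xi=\tau(d)u_g\xi=E(u_gd)\xi$. The elements $u_gd$ span a weakly dense $*$-subalgebra of $\Mm$, which is therefore dense for the seminorm $\|xp\|_2$. Lemma~\ref{lem_criterion} now shows that $Q=p\Nn p$.
\end{proof}

\end{document}
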